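\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak m}
\newcommand{\snk}{\mathsf{sn}_\kappa}
\newcommand{\TCD}{\mathsf{TCD}}
\newcommand{\BM}{\mathsf{BM}}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\title{Globalization of timelike curvature-dimension bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the timelike curvature-dimension condition does not depend on the transport exponent and coincides with its weak version. In particular, it is stable. The dimension parameter is at least two, and geodesics may branch. The basic tool is a weighted Alexandrov's lemma for flows.
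\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Recall that lower bounds on timelike Ricci curvature can be expressed by optimal transport \cite{Mc,MS}, and thus make sense on nonsmooth spacetimes \cite{CMo}. One fixes an exponent $p<1$, $p\ne0$, maximizes the integral of $\ell^p/p$, where $\ell$ is the time separation, and requires an entropy to be convex along the transport. On a smooth spacetime the choice of $p$ is irrelevant. In general there is no preferred exponent, which leads to a basic question: do different exponents define the same curvature bound?

By a \emph{measured spacetime} we mean a proper metric space $(X,d)$ with a Radon measure $\m$ of full support and a function $\ell\colon X^2\to\{-\infty\}\cup[0,\infty)$ having the following properties.
\begin{itemize}
\item[(S1)] $\ell(x,z)\ge\ell(x,y)+\ell(y,z)$, the causal relation $\{\ell\ge0\}$ is closed, and $\max\{\ell,0\}$ is continuous.
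\item[(S2)] The points lying causally between two compact sets form a compact set.
\item[(S3)] If $\ell(x,y)>0$, then $x$ and $y$ are joined by a \emph{geodesic}, that is, a continuous curve $\gamma\colon[0,1]\to X$ with $\ell(\gamma_s,\gamma_t)=(t-s)\ell(\gamma)$ for $s<t$, where $\ell(\gamma)=\ell(\gamma_0,\gamma_1)>0$. For $\delta>0$, the geodesics with $\ell(\gamma)\ge\delta$ and ends in a given compact set form a compact subset of $C([0,1],X)$.
\end{itemize}
These are the usual properties of globally hyperbolic regular Lorentzian length spaces; see \cite{KS,Br}.

Put $c=\ell^p/p$, with $c=-\infty$ on non-causal pairs, and also on null pairs if $p<0$. A coupling of two compactly supported probability measures is \emph{optimal} if $\int c$ is finite and maximal. It is \emph{timelike} if it is concentrated on $\{\ell>0\}$. The pair of measures is \emph{dualisable} if it has a timelike optimal coupling. It is \emph{strongly dualisable} if, moreover, its optimal couplings are exactly the couplings concentrated on some $c$-cyclically monotone subset of $\{\ell>0\}$. An \emph{optimal plan} is a probability measure $\nu$ on geodesics whose ends form an optimal coupling. We write $\nu_t$ for the law of $\gamma_t$ and $\rho_t$ for the density of its absolutely continuous part.

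We use the conditions of Cavalletti--Mondino \cite{CMo} and Braun \cite{Br} in the following form. Each asks that every dualisable pair of compactly supported, absolutely continuous measures be joined by an optimal plan satisfying an inequality for all $t$. The coefficients $\sigma$ and $\tau$ are recalled below.
\begin{itemize}
\item $\TCD_p(K,N)$ -- for all $N'\ge N$,
$$\int\rho_t^{1-1/N'}d\m\ge\int\Big(\tau^{(1-t)}_{K,N'}(\ell)\rho_0(\gamma_0)^{-1/N'}+\tau^{(t)}_{K,N'}(\ell)\rho_1(\gamma_1)^{-1/N'}\Big)d\nu .$$
\item $\TCD^*_p(K,N)$ -- the same, with $\sigma^{(t)}_{K\ell^2/N'}$ in place of $\tau^{(t)}_{K,N'}(\ell)$.
\item $\TCD^e_p(K,N)$ -- for ends of finite entropy, $U_t=e^{-\Ent(\nu_t)/N}$ satisfies $U_t\ge\sigma_\kappa^{(1-t)}U_0+\sigma^{(t)}_\kappa U_1$, where $\kappa=\frac KN\int\ell^2d\nu$.
\end{itemize}
Each has a \emph{weak} version, in which only strongly dualisable pairs are tested.

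Dependence on $p$ was posed as a problem in the introduction of \cite{ACCMS}, where its metric counterpart is solved for essentially non-branching spaces. A second problem comes from the stability theorems of \cite{CMo,Br}, which assume the full condition but give only the weak one in the limit. Under timelike essential non-branching, Braun \cite{Br} identifies the weak and full versions, and also $\TCD_p^*$ and $\TCD_p^e$. We also understand that A.~Akdemir has announced a Lorentzian version of the Cavalletti--Milman theorem \cite{CMi} under a non-branching hypothesis. We make no such hypothesis.

We start from a condition implied by all those above. For $\Gamma\subset\{\ell>0\}$, let $Z_\lambda(\Gamma)$ be the set of points $\gamma_\lambda$ on geodesics with $(\gamma_0,\gamma_1)\in\Gamma$. Say that $X$ satisfies $\BM_p(K,N)$ if for each compact $C\subset X$ there is $\delta>0$ with the following property. Suppose that the probability measures $\mu_0\le\m/v$ and $\mu_1\le\m/w$ are strongly dualisable by means of a compact set $\Gamma\subset C^2\cap\{d\le\delta\}$. Then
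\begin{equation}\label{BM}
\m(Z_\lambda(\Gamma))^{1/N}\ge\sigma_\kappa^{(1-\lambda)}v^{1/N}+\sigma_\kappa^{(\lambda)}w^{1/N}
\end{equation}
whenever $0<\lambda<1$, $\kappa<\pi^2$, and $\kappa\le K\ell^2/N$ on $\Gamma$. Only short transports are tested here. The inequality is a relative of the strong Brunn--Minkowski inequality of \cite{MPR}.

\begin{thmA}
Let $2\le N<\infty$, and let $X$ satisfy $\BM_{p_0}(K,N)$ for one exponent $p_0$. Let $p$ be any exponent, and let $q$ be a timelike $p$-optimal coupling of compactly supported probability measures $\rho_0\m$ and $\rho_1\m$. Then these measures are joined by a $p$-optimal plan $\nu$, under which $\ell$ has the same law as under $q$, such that $\nu_t\ll\m$ and
\begin{equation}\label{main}
\int f(\rho_t^{-1/N})\,d\nu_t\ge\int\bigg[(1-\theta)f\bigg(\frac{\tau^{(1-t)}_{K,N}(\ell)}{(1-\theta)\rho_0(\gamma_0)^{1/N}}\bigg)+\theta f\bigg(\frac{\tau^{(t)}_{K,N}(\ell)}{\theta\rho_1(\gamma_1)^{1/N}}\bigg)\bigg]d\nu
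\end{equation}
for all $t,\theta\in(0,1)$ and all continuous concave nondecreasing $f\colon[0,\infty)\to[0,\infty)$ with $f(0)=0$. Here $f(\infty)=\sup f$.
\end{thmA}

This settles both problems.

\begin{thmB}
Fix $K\in\mathbb R$ and $2\le N<\infty$. On a measured spacetime, the conditions $\TCD_p(K,N)$, $\TCD^*_p(K,N)$, $\TCD^e_p(K,N)$, their weak versions, and $\BM_p(K,N)$, for all $p<1$ with $p\ne0$, are equivalent to one another.
\end{thmB}

\begin{cor}\label{stab}
Let $X_j$ and $X$ be measured spacetimes that are closed subspaces of a proper space satisfying {\rm(S1)} and {\rm(S2)}. Suppose that $\m_j\to\m$ against compactly supported continuous functions. If each $X_j$ satisfies one of the conditions in Theorem B, with fixed $K$ and $N$, then $X$ satisfies all of them.
\end{cor}

Our argument does not cover $1<N<2$, because it uses the concavity of a mean of order $1/(N-1)$.

The iteration in Lemma \ref{alex} is modeled on N.~Li's globalization theorems for Alexandrov spaces \cite{Li}. There a crude comparison holds at every point of a geodesic, while the sharp one is known only on a portion of it. A weighted Alexandrov's lemma adds up the thin comparisons through their second order coefficients, and an iteration improves the crude bound. Here flows replace triangles, and the sharp comparison is available at almost every time. Section 1 proves the corresponding Alexandrov's lemma. Section 2 gives the crude comparison and compares second order coefficients along a geodesic. Section 3 obtains the sharp comparison at randomly chosen times. The theorems are proved in Section 4, and Section 5 contains examples.

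Several other ideas are borrowed. The splitting of volume into longitudinal and transversal factors, and the metric analogues of Lemmas \ref{second} and \ref{change}, are due to Cavalletti and Milman \cite{CMi}; see \cite{ACCMS} for general exponents. Optimizing the thickness of slabs goes back to \cite{CS}. The approximation by finitely many targets in Lemma \ref{crude} follows \cite{CH}. The blocks in Lemma \ref{const} are a version of the Dulmage--Mendelsohn decomposition \cite{DM}.

\bigskip
\begin{center}{\bf Notation and conventions}\end{center}
\begin{itemize}
\item $n=N-1\ge1$.
\item $\snk$ -- the solution of $y''+\kappa y=0$ with $y(0)=0$ and $y'(0)=1$.
\item $\sigma^{(t)}_\kappa=\snk(t)/\snk(1)$ for $\kappa<\pi^2$, and $\infty$ otherwise. It is increasing and log-convex in $\kappa$ \cite[Lemma 2.11]{EKS}.
\item $\tau^{(t)}_{K,N}(\ell)=t^{1/N}\big(\sigma^{(t)}_{K\ell^2/(N-1)}\big)^{1-1/N}$.
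\item $e_t(\gamma)=\gamma_t$, and $|\nu|$ is the total mass of $\nu$.
\end{itemize}

\section{Weighted Alexandrov's lemma for flows}

In this section $G\subset C([0,1],X)$ is compact and \emph{closed under crossing}: if two of its curves meet at a time $s\in(0,1)$, then following the first until time $s$ and the second afterwards gives a curve in $G$. A finite measure $m_t$ on $X$ is given for each time under consideration.

A \emph{flow} is a finite measure $\nu$ on a standard Borel space together with a measurable map $\gamma$ into $G$. A \emph{volume} at time $t$ is a measurable function $v$ on this space, bounded between positive constants, with $(\gamma_t)_\#(v\nu)\le m_t$.

Fix $r<s<t$ and a concave, nondecreasing, $1$-homogeneous function $M\colon(0,\infty)^2\to(0,\infty)$. For compact $A,B\subset X$ put
$$G(A,B)=\{\gamma\in G:\gamma_r\in A,\ \gamma_t\in B\},\qquad Z(A,B)=e_sG(A,B).$$
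We call $(r,s,t)$ \emph{$M$-good} if
\begin{equation}\label{good}
\int M(v,w)\,d\nu\le m_s(Z(A,B))
\end{equation}
for all $A,B$ and all flows in $G(A,B)$ with volumes $v,w$ at times $r,t$.

\begin{lem}\label{const}
It is enough to check \eqref{good} for constant $v$ and $w$.
\end{lem}

\begin{proof}
Let $\Gamma=(e_r,e_t)G(A,B)$. A pair of Borel sets $(A',B')$ is a \emph{cover} if every $(x,y)\in\Gamma$ has $x\in A'$ or $y\in B'$. We use the max-flow min-cut theorem for measures \cite[Section 3]{Ke}: the largest mass of a measure on $\Gamma$ with marginals at most $m_r$ and $\lambda m_t$ equals the least value of $m_r(A')+\lambda m_t(B')$ over covers, and both are attained.

For $\lambda_i=(1+\epsilon)^i$, $i\in\mathbb Z$, take a maximal measure $q_i$ and a minimal cover $(A_i,B_i)$. If $i<j$, then $(A_i\cap A_j,B_i\cup B_j)$ and $(A_i\cup A_j,B_i\cap B_j)$ are covers. Their values at $\lambda_i$ and $\lambda_j$ have no larger sum, so they too are minimal. Working outwards from $i=0$, we may thus assume that $A_i$ increases and $B_i$ decreases. Set
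$$A^i=A_{i+1}\setminus A_i,\qquad B^i=B_i\setminus B_{i+1},\qquad b_i=m_t(B^i).$$
Minimality at $\lambda_{i+1}$ gives $m_r(A^i)\le\lambda_{i+1}b_i$. The covering property gives
\begin{equation}\label{tri}
\Gamma\cap(A^i\times B^j)=\varnothing\quad\text{for }j<i.
\end{equation}

Equality in the duality forces $q_i(A_i\times B_i)=0$, and forces the second marginal of $q_i$ to equal $\lambda_im_t$ on $B_i$. So the restriction of $q_i$ to $X\times B^i$ lies on $A^i\times B^i$ and has mass $\lambda_ib_i$. It lifts to a flow with constant volumes $1$ and $1/\lambda_i$. Apply the hypothesis to its restrictions to compact rectangles in $(A\cap A^i)\times(B\cap B^i)$. The resulting sets $Z$ are disjoint for different $i$, since a crossing would violate \eqref{tri}. By inner regularity,
\begin{equation}\label{blocks}
m_s(Z(A,B))\ge\sum_iM(\lambda_i,1)b_i.
\end{equation}

Now take any flow in $G(A,B)$ with volumes $v,w$. We have $m_r(A_i)\le\lambda_im_t(X)$ and $m_t(B_i)\le m_r(X)/\lambda_i$. Hence almost every curve has $\gamma_r\notin\bigcap A_i$ and $\gamma_t\notin\bigcap B_i$. By the covering property, it has $\gamma_r\in A^i$ and $\gamma_t\in B^j$ for some $i\le j$. Let $(P_i,Q_i)$ be a supergradient of $M$ at $(\lambda_i,1)$. Then $P_i,Q_i\ge0$, and $Q_i$ is nondecreasing. On such a curve, $M(v,w)\le P_iv+Q_iw\le P_iv+Q_jw$. Therefore
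$$\int M(v,w)\,d\nu\le\sum_i\big(P_im_r(A^i)+Q_ib_i\big)\le(1+\epsilon)\sum_iM(\lambda_i,1)b_i.$$
Use \eqref{blocks} and let $\epsilon\to0$.
\end{proof}

A \emph{rerouting} of a flow on $[r,t]$ is a new flow in $G$ that carries two copies of the old one. Each copy has the old law. The new curve agrees with the left copy on $[0,r]$ and with the right copy on $[t,1]$. Volumes at times $\le r$ are read from the left copy, and those at times $\ge t$ from the right copy. They remain volumes.

\begin{lem}\label{reroute}
If $(r,s,t)$ is $M$-good, then every flow with volumes $v,w$ at times $r,t$ has a rerouting on $[r,t]$ for which $M(v,w)$ is a volume at time $s$.
\end{lem}

\begin{proof}
Let $\mathcal P$ be the set of laws of triples $(\gamma,v,w)$, with $\gamma\in G$, having the given laws of $(\gamma_r,v)$ and $(\gamma_t,w)$. It is compact and convex. We need $\pi\in\mathcal P$ with
\begin{equation}\label{test}
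\int g(\gamma_s)M(v,w)\,d\pi\le\int g\,dm_s
\end{equation}
for every continuous $g\ge0$ on $e_sG$. Gluing copies of the old flow to $\pi$ along $(\gamma_r,v)$ and $(\gamma_t,w)$ then gives the rerouting. By the minimax theorem, we may let $\pi$ depend on $g$.

Let $\chi(x,y)$ be the minimum of $g(\gamma_s)$ over $G(\{x\},\{y\})$, with $\min\varnothing=\infty$. This cost is lower semicontinuous. Take a $\chi$-minimizing coupling of the laws of $\gamma_r$ and $\gamma_t$. Lift it measurably to minimizing curves and glue on $v,w$, to get $\pi\in\mathcal P$. Kantorovich duality \cite[Theorem 5.10(i)]{Vi} gives bounded continuous $a,b$ such that
$$a(x)+b(y)\le\chi(x,y),\qquad\int\big(g(\gamma_s)-a(\gamma_r)-b(\gamma_t)\big)\,d\pi<\epsilon .$$
For $h\in\mathbb R$, let $G_h=\{\gamma\in G:a(\gamma_r)\ge h,\ b(\gamma_t)\ge-h\}$. If $z\in e_sG_h\cap e_sG_{h'}$, crossing at $z$ shows that $|h-h'|\le g(z)$. By \eqref{good} and Fubini's theorem,
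$$\int\big(a(\gamma_r)+b(\gamma_t)\big)_+M\,d\pi=\int_{\mathbb R}\int_{G_h}M\,d\pi\,dh\le\int_{\mathbb R}m_s(e_sG_h)\,dh\le\int g\,dm_s .$$
Since $M(v,w)$ is bounded, letting $\epsilon\to0$ gives \eqref{test}.
\end{proof}

We say that $(r,s,t)$ has the \emph{crude bound} $\beta>0$ if $m_s(Z(A,B))\ge\beta\,m_r(e_rG(A,B))$ for all $A,B$. The triple is then good for $M=\beta v$, whatever $m_t$ is. Taking $w=1$ and $m_t$ equal to the law of $\gamma_t$, we can make $\beta v$ a volume at time $s$ without any assumption at time $t$.

For $\kappa<\pi^2$ put
$$M_\kappa(v,w)=\Big(\frac{\snk(t-s)}{\snk(t-r)}v^{1/n}+\frac{\snk(s-r)}{\snk(t-r)}w^{1/n}\Big)^n.$$
This function depends on the triple, and is concave because $n\ge1$.

\begin{lem}[Weighted Alexandrov's lemma]\label{alex}
Let $t_0<\dots<t_k$. If each $(t_{j-1},t_j,t_{j+1})$ is $M_\kappa$-good and has some crude bound, then each $(t_0,t_j,t_k)$ is $M_\kappa$-good.
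\end{lem}

\begin{proof}
By Lemma \ref{const} and scaling, it suffices to consider a flow of mass one in $G(A,B)$ with constant volumes $v_0,v_k$ at times $t_0,t_k$. Using the crude bounds successively, reroute it to have a volume $v_j$ at each $t_j$. Put $y_j=\int v_j^{1/n}d\nu$. Jensen's inequality gives
\begin{equation}\label{ybound}
y_j^n\le m_{t_j}(e_{t_j}G(A,B)).
\end{equation}
Let $\alpha_j,\alpha_j'$ be the two coefficients in $M_\kappa$ for $(t_{j-1},t_j,t_{j+1})$. Lemma \ref{reroute} lets us replace $y_j$ by $\alpha_jy_{j-1}+\alpha'_jy_{j+1}$ without changing the other $y_i$. Cycle through the indices $0<j<k$, making this replacement whenever it increases $y_j$. By \eqref{ybound} the values converge. Their limits satisfy \eqref{ybound} and $y_j\ge\alpha_jy_{j-1}+\alpha_j'y_{j+1}$.

Solutions of $y''+\kappa y=0$ satisfy these relations with equality. Subtract the solution with end values $y_0,y_k$, and divide by a solution positive on $[0,1]$, which exists since $\kappa<\pi^2$. The resulting sequence vanishes at both ends, and each interior term is at least a weighted average of its neighbors. So it is nonnegative. Now \eqref{ybound} gives $M_\kappa(v_0,v_k)\le m_{t_j}(e_{t_j}G(A,B))$.
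\end{proof}

\section{Comparisons near calibrated geodesics}

In Sections 2 and 3 we assume $\BM_{p_0}(K,N)$. We fix an exponent $p$ and a nonempty compact $c$-cyclically monotone set $\Gamma\subset\{\ell>0\}$, with projections $X_0$ and $X_1$. Put $c_T=T^{1-p}c$. By (S1) and strict concavity,
\begin{equation}\label{super}
c_{S+T}(x,z)\ge c_S(x,y)+c_T(y,z).
\end{equation}
A finite equality forces the speeds $\ell(x,y)/S$, $\ell(y,z)/T$ and $\ell(x,z)/(S+T)$ to agree.

\begin{lem}\label{pot}
There are continuous functions $\varphi_i$ on $X_i$ with $\varphi_1(y)-\varphi_0(x)\ge c(x,y)$ on $X_0\times X_1$, and with equality on $\Gamma$.
\end{lem}

\begin{proof}
For $g=(x,y)$ and $g'=(x',y')$ in $\Gamma$, put $W(g,g')=c(x,y')-c(x',y')$. Its sum around any cycle is nonpositive. It is bounded above by some $C>0$, and tends uniformly to zero near the diagonal. Partition $\Gamma$ into $k$ sets on each of which $|W|\le1$. A chain with both ends in one of these sets has sum at most $1$. Cutting an arbitrary chain at its last visit to its initial set, and repeating, bounds its sum by $k(1+C)$.

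Let $\psi(g)$ be the supremum of the sums over chains ending at $g$. It is finite, and $\psi(g')\ge\psi(g)+W(g,g')$. It follows that $\psi$ is continuous, that $\psi(g)$ depends only on $x$, and that $\psi(g)+c(x,y)$ depends only on $y$. Take these as $\varphi_0$ and $\varphi_1$.
\end{proof}

For $0<t\le1$ set $\varphi_t(x)=\max_{y\in X_0}(\varphi_0(y)+c_t(y,x))$. This extends $\varphi_1$, and
\begin{equation}\label{cal}
\varphi_t(y)\ge\varphi_s(x)+c_{t-s}(x,y)\qquad(s<t).
\end{equation}
Let $G$ be the set of geodesics from $X_0$ to $X_1$ with $\ell(\gamma)\ge\min_\Gamma\ell$ and $\varphi_1(\gamma_1)-\varphi_0(\gamma_0)=c(\gamma_0,\gamma_1)$. It is compact. Along its curves, $\varphi_t(\gamma_t)=\varphi_0(\gamma_0)+t\ell^p/p$. In particular, $\varphi_t$ is continuous on $X_t=e_tG$.

\begin{lem}\label{splice}
Let $\gamma,\gamma'\in G$, $r<t$ and $(r,t)\ne(0,1)$. Suppose that $\varphi_t(\gamma'_t)-\varphi_r(\gamma_r)=c_{t-r}(\gamma_r,\gamma'_t)$. Then $\ell(\gamma_r,\gamma'_t)>0$, and joining $\gamma|_{[0,r]}$ to $\gamma'|_{[t,1]}$ by any geodesic gives a curve in $G$. Moreover, $G$ is closed under crossing.
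\end{lem}

\begin{proof}
In either case the costs of the pieces add up to $\varphi_1(\gamma'_1)-\varphi_0(\gamma_0)\ge c(\gamma_0,\gamma'_1)$. So equality holds in \eqref{super}, and all pieces have the same speed.
\end{proof}

Thus for $0<t<1$ the length $\ell(\gamma)$ is a continuous function $\ell_t(x)$ of $t$ and $x=\gamma_t$. Rerouting on an interval other than $[0,1]$ preserves the law of the length. For a compact interval $I$, the family $G_I=\{\gamma\in G:\ell(\gamma)\in I\}$ is closed under crossing.

\begin{lem}\label{crude}
There are $\delta_0\in(0,\frac12)$ and a positive function $\beta(\lambda)$, tending to $1$ as $\lambda\to0$, with the following property. If $0\le r<s<t\le1$ and $t-r\le\delta_0$, then $(r,s,t)$ has the crude bound $\beta(\frac{s-r}{t-r})$ for $G$ and $\m$. The same holds with time reversed, and also for $G_I$ when $r>0$.
\end{lem}

\begin{proof}
Put $\lambda=\frac{s-r}{t-r}$. First let $A'$ be compact and let $y$ be a point such that all pairs in $A'\times\{y\}$ are timelike, sufficiently short, and in a fixed compact set. For a small closed ball $B'$ about $y$, the cost is continuous on $A'\times B'$. If $\m(A')>0$, Kantorovich duality shows that the uniform measures on $A'$ and $B'$ are admissible in \eqref{BM}. Shrinking $B'$ gives
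\begin{equation}\label{mcp}
\m(Z_\lambda(A'\times\{y\}))\ge\beta(\lambda)\m(A'),
\end{equation}
where $\beta(\lambda)=(\sigma^{(1-\lambda)}_{\kappa_0})^N$ for a fixed $\kappa_0\le0$.

We may replace $A$ and $B$ by $e_rG(A,B)$ and $e_tG(A,B)$. For $x\in A$, we then have $\varphi_r(x)=\min_{y\in B}(\varphi_t(y)-c_{t-r}(x,y))$, with a timelike minimizer. Take a finite $\epsilon$-net $\{y_i\}$ of $B$ and numbers $\psi_i$ with $|\psi_i-\varphi_t(y_i)|<\epsilon$. Write $g_i^T=\psi_i-c_T(\cdot,y_i)$. By avoiding countably many differences $\psi_i-\psi_j$, we arrange that $\{g_i^{t-s}=g_j^{t-s}<\infty\}$ is $\m$-null for $i\ne j$.

Choose disjoint compact $A_i\subset A$, of total measure at least $\m(A)-\epsilon$, such that $i$ minimizes $g_i^{t-r}$ on $A_i$. As $\epsilon\to0$, every limit of pairs in $A_i\times\{y_i\}$ gives equality in \eqref{cal}. By Lemma \ref{splice}, it belongs to $(e_r,e_t)G(A,B)$. So for small $\delta_0$ and $\epsilon$ these pairs are timelike and short, and \eqref{mcp} applies.

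By \eqref{super}, the index $i$ minimizes $g_i^{t-s}$ on $Z_\lambda(A_i\times\{y_i\})$. These sets are therefore essentially disjoint, and their union has measure at least $\beta(\lambda)(\m(A)-\epsilon)$. By Lemma \ref{splice} and compactness, the union eventually lies in any given neighborhood of $Z(A,B)$. This proves the bound.

The argument is symmetric in time. For $r>0$ we have $G_I(A,B)=G(A\cap e_rG_I,B)$, which gives the last assertion.
\end{proof}

We turn to the second order terms. For fixed $x$, the function $\varphi_t(x)$ is convex in $t^{1-p}$. If it is finite, it is thus locally semiconvex in $t$, and twice differentiable for almost every $t$. For $x=\gamma_t$ with $\gamma\in G$ and $0<t<1$, we have
\begin{equation}\label{squeeze}
\varphi_0(\gamma_0)+c_{t+h}(\gamma_0,x)\le\varphi_{t+h}(x)\le\varphi_1(\gamma_1)-c_{1-t-h}(x,\gamma_1).
\end{equation}
For a pair at time separation $T\ell$,
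\begin{equation}\label{taylor}
c_{T+h}=\ell^p\Big(\frac Tp+\frac{1-p}ph-\frac{1-p}{2T}h^2+O(h^3)\Big).
\end{equation}
Hence $\partial_t\varphi_t(x)=\frac{1-p}p\ell_t(x)^p$. The first order expansion has remainder $O(h^2)$, uniformly for $t$ in compact subsets of $(0,1)$. Applying it at two times shows that $\ell_t(x)$ is locally Lipschitz on $T_x=\{t\in(0,1):x\in X_t\}$.

Call $(t,x)$ \emph{regular} if the second derivative exists, and define $z_t(x)$ by
$$\partial_t^2\varphi_t(x)=-(1-p)\ell_t(x)^pz_t(x).$$
Elsewhere put $z_t(x)=0$. By \eqref{squeeze}, $-\frac1{1-t}\le z_t\le\frac1t$. Fix a base time $o\in(0,1)$. For $o<t<1$ define
\begin{equation}\label{omega}
\omega_t=1-(t-o)z_t\in\Big[\frac ot,\frac{1-o}{1-t}\Big],\qquad m_t=\ell_t^{p+1}\omega_t\,\m|_{X_t}.
\end{equation}

\begin{lem}\label{second}
Let $\gamma\in G$, $o<s<t<1$ and $\lambda=\frac{s-o}{t-o}$. If $(s,\gamma_s)$ and $(t,\gamma_t)$ are regular, then
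$$\frac1{\omega_s(\gamma_s)}\ge1-\lambda+\frac\lambda{\omega_t(\gamma_t)}.$$
\end{lem}

\begin{proof}
Expand $\varphi_{t+k}(\gamma_t)-\varphi_{s+h}(\gamma_s)\ge c_{t-s+k-h}(\gamma_s,\gamma_t)$ by \eqref{taylor}. The terms of order zero and one cancel, leaving
$$z_tk^2-z_sh^2\le\frac{(k-h)^2}{t-s}\qquad\text{for all }h,k\in\mathbb R.$$
Let $J$ be the affine function with $J(o)=1$ and $J(t)=1/\omega_t$. Then $z_t=J'/J(t)$. Taking $h=J(s)$ and $k=J(t)$ gives $z_s\ge J'/J(s)$, that is, $\omega_s\le1/J(s)$.
\end{proof}

Define the \emph{label} of $\gamma\in G$ to be $\varphi_o(\gamma_o)$. It equals $\Phi_t(\gamma_t)$, where $\Phi_t=\varphi_t-(t-o)\ell_t^p/p$. For a label $a$, put
$$u_a(x)=\max\{\ell(\gamma_o,x):\gamma\in G\text{ has label }a\}.$$
By (S1) and \eqref{cal}, for curves of label $a$ and $t>o$,
\begin{equation}\label{u}
u_a(y)\ge u_a(x)+\ell(x,y),\qquad u_a(\gamma_t)=(t-o)\ell(\gamma).
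\end{equation}
If $\gamma$ and $\gamma'$ both have label $a$, then Lemma \ref{splice}, applied on $[o,t]$, gives
\begin{equation}\label{same}
\ell(\gamma_o,\gamma'_t)\ge u_a(\gamma'_t)\quad\Longrightarrow\quad\ell(\gamma)=\ell(\gamma').
\end{equation}

\begin{lem}\label{change}
On $\{(t,x):o<t<1,\ x\in X_t\}$, the map $(t,x)\mapsto(\Phi_t(x),x)$ is injective. It sends $\ell_t^p\omega_t\,dt\,d\m$ to the restriction of $da\,d\m$ to its image.
\end{lem}

\begin{proof}
Suppose that $x=\gamma_s=\gamma'_t$, where both curves have label $a$. Then $\ell(\gamma_o,x)=u_a(x)$. So the lengths agree by \eqref{same}, and $s=t$ by \eqref{u}. For fixed $x$, the function $\Phi_t(x)$ is locally Lipschitz on $T_x$. It equals $\varphi_t-\frac{t-o}{1-p}\partial_t\varphi_t$, and so has derivative $-\ell_t^p\omega_t$ almost everywhere. The one-dimensional area formula completes the proof.
\end{proof}

\section{Globalization at random times}

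In this section goodness refers to $G_I$ and the measures $m_t$ in \eqref{omega}. Fix a number $k$ with $k\le K\ell^2$ for all $\ell\in I$.

\begin{lem}\label{thin}
For almost every triple $o<r<s<t<1$ with $t-r$ sufficiently small, $(r,s,t)$ is good for $M=(\alpha_{1-\lambda}v^{1/n}+\alpha_\lambda w^{1/n})^n$, where
$$\lambda=\frac{s-r}{t-r},\qquad\alpha_\lambda=\lambda\Big(\frac1\lambda\,\sigma^{(\lambda)}_{k(t-r)^2/N}\Big)^{N/n}.$$
\end{lem}

\begin{proof}
Let $\mathcal H$ be the countable family of finite unions of closed balls in $G_I$, with rational radii and centers in a fixed countable dense set. For $H\in\mathcal H$ and rational $v,w>0$, put $V_H(s)=m_s(e_sH)$. Let $F_{H,v,w}(r,t)$ be the largest mass of a measure $\nu$ on $H$ with $v\nu_r\le m_r$ and $w\nu_t\le m_t$. The admissible triples $(r,t,\nu)$ form a Borel set with compact sections. So these locally bounded functions are measurable, and maximizers $\nu^{r,t}$ can be chosen measurably. Assume that $s$ is a Lebesgue point of every $V_H$, and that $(r,t)$ is a Lebesgue point of every $F_{H,v,w}$.

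By Lemma \ref{const} and continuity, it suffices to treat a flow $\nu$ in $G_I(A,B)$ with constant rational volumes $v,w$. Fix $\theta_0,\theta_1>0$ and $\kappa<k(t-r)^2/N$. For variable times $(r',t')$, write
$$s'=(1-\lambda)r'+\lambda t',\qquad j'=\theta_1(r'-o)-\theta_0(t'-o),$$
and let $j$ be the value of $j'$ at $(r,t)$. The parallelogram $\Pi=\{|s'-s|\le\delta,\ |j'-j|\le\delta\}$ has area $4\delta^2/\bar\theta$, where $\bar\theta=(1-\lambda)\theta_0+\lambda\theta_1$.

Let $H'\in\mathcal H$ be a neighborhood of $G_I(A,B)$. By compactness there is $H\in\mathcal H$ containing $G_I(A,B)$ such that, for all small $\delta$,
\begin{equation}\label{near}
\gamma\in G_I,\quad(r',t')\in\Pi,\quad\gamma_{r'}\in e_{r'}H,\quad\gamma_{t'}\in e_{t'}H\quad\Longrightarrow\quad\gamma\in H'.
\end{equation}

Consider the measure $\eta=d\nu^{r',t'}(\gamma)\,dr'dt'$ on $\Pi\times H$. Define on this space
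$$a=\varphi_o(\gamma_o),\qquad b=\ell(\gamma)j',\qquad x=\gamma_{r'},\qquad y=\gamma_{t'}.$$
The law of $(r',x,t')$ is at most $v^{-1}\ell_{r'}^{p+1}\omega_{r'}\,dr'd\m\,dt'$. For fixed $(r',x)$ we have $|db|=\theta_0\ell_{r'}(x)\,dt'$. By Lemma \ref{change}, the law of $(a,b,x)$ is at most $(\theta_0v)^{-1}da\,db\,d\m$. Likewise, the law of $(a,b,y)$ is at most $(\theta_1w)^{-1}da\,db\,d\m$. Disintegrate $\eta=\iint\eta_{ab}\,da\,db$. For almost every $(a,b)$,
\begin{equation}\label{slab}
x_\#\eta_{ab}\le\frac{\m}{\theta_0v},\qquad y_\#\eta_{ab}\le\frac{\m}{\theta_1w}.
\end{equation}

We next identify the $p_0$-optimal couplings of these two measures. Let $E_{ab}\subset\Pi\times H$ be the compact level set of $(a,b)$. Let $\Gamma_{ab}$ be the compact set of pairs $(x,y)\in x(E_{ab})\times y(E_{ab})$ such that
\begin{equation}\label{radial}
\ell(x,y)=u_a(y)-u_a(x),\qquad\theta_1u_a(x)-\theta_0u_a(y)=b.
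\end{equation}
By \eqref{u}, the coupling given by $\eta_{ab}$ lies on $\Gamma_{ab}$. Every causal coupling has $\ell(x,y)\le u_a(y)-u_a(x)$. On the line, the increasing coupling is the unique maximizer of a strictly concave function of the displacement, and here it is described by the second equation in \eqref{radial}. So $\Gamma_{ab}$ is cyclically monotone for the exponent $p_0$, and the $p_0$-optimal couplings are exactly those concentrated on it.

Take $(x,y)\in\Gamma_{ab}$, with $x$ coming from $(r',t',\gamma)\in E_{ab}$ and $y$ from $(r'',t'',\gamma')\in E_{ab}$. The first equation in \eqref{radial} gives $\ell(\gamma_o,y)\ge u_a(y)$, so $\ell(\gamma)=\ell(\gamma')$ by \eqref{same}. The second then gives $t''=t'$. Thus $\ell(x,y)=(t'-r')\ell(\gamma)>0$. Since the labels agree, Lemma \ref{splice} applies on $[r',t']$. By \eqref{near}, every geodesic from $x$ to $y$ is the restriction to $[r',t']$ of a curve in $H'$ with label $a$ and length $\ell(\gamma)$.

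Therefore \eqref{BM} applies to $\Gamma_{ab}$ when $t-r$ and $\delta$ are small. After normalizing \eqref{slab}, it gives
\begin{equation}\label{slabBM}
\m(Z_\lambda(\Gamma_{ab}))\ge C|\eta_{ab}|,\qquad C=\big(\sigma_\kappa^{(1-\lambda)}(\theta_0v)^{1/N}+\sigma_\kappa^{(\lambda)}(\theta_1w)^{1/N}\big)^N.
\end{equation}
We have also shown that every triple $(a,b,z)$ with $z\in Z_\lambda(\Gamma_{ab})$ has the form
$$(\Phi_{s'}(z),\ \ell_{s'}(z)j',\ z),\qquad|s'-s|\le\delta,\quad|j'-j|\le\delta,\quad z\in e_{s'}H'.$$
Integrate \eqref{slabBM} in $(a,b)$ and use Lemma \ref{change} again:
$$2\delta\int_{s-\delta}^{s+\delta}V_{H'}(s')\,ds'\ge C\iint_\Pi F_{H,v,w}.$$
As $\delta\to0$, this becomes $V_{H'}(s)\ge CF_{H,v,w}(r,t)/\bar\theta\ge C|\nu|/\bar\theta$. Shrink $H'$ to $G_I(A,B)$ and let $\kappa\to k(t-r)^2/N$. By H\"older's inequality and its equality case, the maximum of $C/\bar\theta$ over $\theta_0,\theta_1$ is $M(v,w)$.
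\end{proof}

Given finitely many intervals $I$, sample an infinite sequence of independent uniform times in $(o,1)$. With probability one, the resulting set $\mathcal T$ has three properties:
\begin{itemize}
\item it is dense;
\item all its sufficiently short triples satisfy Lemma \ref{thin};
\item for each $t\in\mathcal T$, the pair $(t,x)$ is regular for $\m$-almost every $x\in X_t$.
\end{itemize}
Fix such a set.

\begin{cor}\label{global}
If $\kappa<\min\{k/n,\pi^2\}$, then every triple in $\mathcal T$ is $M_\kappa$-good.
\end{cor}

\begin{proof}
Uniformly in $\lambda\in(0,1)$, we have $\log(\sigma_x^{(\lambda)}/\lambda)=(1-\lambda^2)(x/6+O(x^2))$. Hence $\alpha_\lambda\ge\sigma^{(\lambda)}_{\kappa(t-r)^2}$ for all $\lambda$ when $t-r$ is small. Short triples in $\mathcal T$ are thus $M_\kappa$-good. They have crude bounds by Lemma \ref{crude}, because $m_t$ is comparable to $\m$ on $X_t$. Refine the given triple within $\mathcal T$ and apply Lemma \ref{alex}.
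\end{proof}

\section{Globalization for timelike couplings}

For $\mu=\rho\m+\mu^s$, put $S_f(\mu)=\int_{\rho>0}\rho f(\rho^{-1/N})\,d\m$. If $V$ is a volume at time $t$ with respect to $\m$, then Jensen's inequality, conditioned on $\gamma_t$, gives
\begin{equation}\label{jensen}
S_f(\nu_t)\ge\int f(V^{1/N})\,d\nu.
\end{equation}
For bounded $f$, the functional $S_f$ is weakly upper semicontinuous, since its integrand is concave and sublinear in $\rho$.

\begin{proof}[{\bf Proof of Theorem A}]
Fix a small $\epsilon>0$. The coupling $q$ is concentrated on a cyclically monotone Borel set \cite{BGMS}. Choose a compact subset $\Gamma\subset\{\ell>0\}$ of it, with $q(\Gamma)>1-\epsilon$, on which $\rho_0(x)$ and $\rho_1(y)$ are bounded between positive constants. Construct $G$ and $\delta_0$ as in Section 2.

Partition the range of lengths in $G$ into finitely many intervals. Take them so short that for the closure $I$ of each there is a constant $\kappa$ with
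$$\min\{K\ell^2/n,\pi^2\}-\epsilon\le\kappa<\min\{K\ell^2/n,\pi^2\}\qquad(\ell\in I).$$
Choose $o$ close to $0$, then $\mathcal T$, and then $t_0<\dots<t_m$ in $\mathcal T$. We arrange that $o/t_0>1-\epsilon$, that all gaps in $0,t_0,\dots,t_m,1$ are less than $\epsilon$, and that $t_0$ and $1-t_m$ are small enough for $\beta(t_0/\delta_0)$ and $\beta((1-t_m)/\delta_0)$ to exceed $1-\epsilon$.

Lift $q|_\Gamma$ to a flow in $G$. With respect to $\m$, it has volumes $1/\rho_0(\gamma_0)$ and $1/\rho_1(\gamma_1)$ at its ends. Reroute it on $[0,\delta_0]$ and on $[1-\delta_0,1]$, using Lemma \ref{crude}. Then
$$v=\frac{1-\epsilon}{\rho_0(\gamma_0)},\qquad w=\frac{1-\epsilon}{\rho_1(\gamma_1)}$$
are $\m$-volumes at $t_0$ and $t_m$.

Consider the part of the flow with length in one interval of the partition. Put
$$y_0=(ov/t_0)^{1/n},\qquad y_m=(\omega_{t_m}(\gamma_{t_m})w)^{1/n}.$$
By \eqref{omega}, $\ell^{p+1}y_j^n$ is an $m_{t_j}$-volume for $j=0,m$. For $j=m-1,\dots,1$, in this order, apply Corollary \ref{global} and Lemma \ref{reroute} to $(t_0,t_j,t_{j+1})$. The two copies in each rerouting have the same length. So we get an $m_{t_j}$-volume $\ell^{p+1}y_j^n$, where
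$$y_j=\frac{\snk(t_{j+1}-t_j)}{\snk(t_{j+1}-t_0)}\,y_0^{(j)}+\frac{\snk(t_j-t_0)}{\snk(t_{j+1}-t_0)}\,y_{j+1}.$$
Here $y_0^{(j)}$ records the value of $y_0$ at this step. In all later steps we read it from the right copy. The identity therefore persists, and $y_0^{(j)}$ has the same law as $y_0$. Solving the recursion gives
$$y_j=\sigma_j^-\bar y_j+\sigma_j^+y_m,\qquad\sigma_j^-=\frac{\snk(t_m-t_j)}{\snk(t_m-t_0)},\quad\sigma_j^+=\frac{\snk(t_j-t_0)}{\snk(t_m-t_0)},$$
where $\bar y_j$ is a convex combination of the $y_0^{(i)}$ with constant coefficients.

Now $V_j=y_j^n/\omega_{t_j}(\gamma_{t_j})$ is an $\m$-volume at $t_j$. In particular, the laws of the $\gamma_{t_j}$ are absolutely continuous, so Lemma \ref{second} applies almost surely. Set $\lambda_j=\frac{t_j-o}{t_m-o}$. That lemma and H\"older's inequality give
\begin{align*}
V_j^{1/N}&\ge\Big(1-\lambda_j+\frac{\lambda_j}{\omega_{t_m}}\Big)^{1/N}(\sigma_j^-\bar y_j+\sigma_j^+y_m)^{n/N}\\
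&\ge(1-\lambda_j)^{1/N}(\sigma_j^-\bar y_j)^{n/N}+\lambda_j^{1/N}(\sigma_j^+)^{n/N}w^{1/N}.
\end{align*}
Curves of different lengths in $G$ cannot meet at time $t_j$. Hence $V_j$ remains a volume when we add the flows for the different intervals. Let $\nu^\epsilon$ be the law of the curve under their sum. Use \eqref{jensen}, followed by the concavity of $f$ and of $y^{n/N}$. For $0<j<m$ we obtain
\begin{equation}\label{approx}
S_f(\nu^\epsilon_{t_j})\ge\int\bigg[(1-\theta)f\bigg(\frac{P_j}{(1-\theta)\rho_0(\gamma_0)^{1/N}}\bigg)+\theta f\bigg(\frac{Q_j}{\theta\rho_1(\gamma_1)^{1/N}}\bigg)\bigg]d\nu^\epsilon,
\end{equation}
where the coefficients
$$P_j=\big((1-\epsilon)^2(1-\lambda_j)\big)^{1/N}(\sigma_j^-)^{n/N},\qquad Q_j=\big((1-\epsilon)\lambda_j\big)^{1/N}(\sigma_j^+)^{n/N}$$
depend on the curve only through its interval of lengths.

It remains to let $\epsilon\to0$. Under $\nu^\epsilon$, each end and the length have the same laws as under $q|_\Gamma$. Since $q$ is timelike, (S3) shows that the measures $\nu^\epsilon$ are tight in the space of geodesics. A subsequential limit $\nu$ has the required marginals and the same law of $\ell$ as $q$. It is therefore an optimal plan.

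Given $t$, choose $t_j\to t$. Along any sequence of curves whose lengths tend to $\ell$, the coefficients $P_j$ and $Q_j$ tend to $\tau^{(1-t)}_{K,N}(\ell)$ and $\tau^{(t)}_{K,N}(\ell)$, also when these are infinite. Normalize the $\nu^\epsilon$ and realize their convergence almost surely, by Skorokhod's theorem. The laws of the ends are dominated by $2\rho_i\m$, so Lusin's theorem shows that $\rho_i(\gamma_i)$ converges in probability. For bounded $f$, Fatou's lemma and upper semicontinuity now turn \eqref{approx} into \eqref{main}, with $S_f(\nu_t)$ on the left. Monotone convergence gives the same for every $f$. Finally, taking $f(x)=\min\{hx,1\}$ and $h\to\infty$ shows that the absolutely continuous part of $\nu_t$ has mass one.
\end{proof}

\begin{proof}[{\bf Proof of Theorem B}]
Each condition implies its weak version. Each weak version implies $\BM_p(K,N)$. Indeed, in the setting of \eqref{BM}, the measure $\nu_\lambda$ is concentrated on $Z=Z_\lambda(\Gamma)$, and both $\int\rho_\lambda^{1-1/N}d\m$ and $U_\lambda$ are at most $\m(Z)^{1/N}$. At the ends we have $\rho_0\le1/v$ and $\rho_1\le1/w$. Also $\tau^{(t)}_{K,N}(\ell)\ge\sigma^{(t)}_{K\ell^2/N}$, by log-convexity. (The definitions in \cite{CMo,Br} use geodesics of measures instead of plans. The same argument applies to them, since every $\lambda$-intermediate measure is concentrated on $Z$.)

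By Theorem A, it remains to derive the full conditions from \eqref{main}. Take $f(x)=x^{N/N'}$ and $\theta=t$. Log-convexity gives
$$t^{1-N/N'}\big(\tau^{(t)}_{K,N}(\ell)\big)^{N/N'}\ge\tau^{(t)}_{K,N'}(\ell)\ge\sigma^{(t)}_{K\ell^2/N'},$$
so $\TCD_p(K,N)$ and $\TCD^*_p(K,N)$ follow.

For ends of finite entropy, take $f(x)=\log(1+x/h)$, add $\log h$ to both sides, and let $h\to0$. The left side is bounded above, because $\nu_t$ has compact support. With $\kappa=\frac KN\int\ell^2d\nu$, log-convexity and Jensen's inequality give
$$\log U_t\ge(1-\theta)\log\frac{\sigma_\kappa^{(1-t)}U_0}{1-\theta}+\theta\log\frac{\sigma_\kappa^{(t)}U_1}{\theta}.$$
Maximizing over $\theta$ proves $\TCD^e_p(K,N)$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{stab}}]
We check $\BM_{1/2}(K,N)$ on $X$, following the weak stability argument of \cite{CMo}. Let $\Gamma,\mu_0,\mu_1,\kappa$ be as in \eqref{BM}, and let $q$ be an optimal coupling. Given $\kappa'<\kappa$, choose a compact neighborhood $W\subset\{\ell>0\}$ of $\Gamma$, in the ambient space, on which $K\ell^2/N\ge\kappa'$.

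Partition a neighborhood of the supports into small sets $E_a$ with $\m$-null boundaries. Replace $q$ on each $E_a\times E_b$ by the multiple of $\m_j|_{E_a}\otimes\m_j|_{E_b}$ with the same mass. A diagonal choice gives couplings $q_j\to q$, supported in $W$, with marginals at most $(1+o(1))\m_j/v$ and $(1+o(1))\m_j/w$.

Let $q_j'$ be optimal for these marginals. Every limit of the $q_j'$ is causal and has cost at least that of $q$. It is thus concentrated on $\Gamma$, and $q_j'(W)\to1$. The normalized restriction of $q_j'$ to $W$ is timelike and optimal. Theorem A and the preceding proof give a plan with the same marginals and cost, for which
$$U_\lambda\ge(1-o(1))\big(\sigma_{\kappa'}^{(1-\lambda)}v^{1/N}+\sigma^{(\lambda)}_{\kappa'}w^{1/N}\big).$$
By (S2), the laws of $(\gamma_0,\gamma_\lambda,\gamma_1)$ subconverge. In the limit the ends are optimally coupled, and the middle point is $\lambda$-intermediate. The entropy is jointly lower semicontinuous in the measure and the reference measure. So the middle marginal is absolutely continuous with respect to $\m$, is concentrated on $Z_\lambda(\Gamma)$, and satisfies the limiting bound. Letting $\kappa'\to\kappa$ gives \eqref{BM}. Now apply Theorem B.
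\end{proof}

\section{Examples}

\begin{example}
In $N$-dimensional Minkowski space, let $\Gamma=\{0\}\times B$, where $B$ is a compact subset of the timelike future of $0$. Then $z_t=1/t$ and $\omega_t=o/t$, so equality holds in Lemma \ref{second}. The measure $\m(X_t)$ is proportional to $t^N$, while $m_t(X_t)$ is proportional to $t^{N-1}$. Thus the weight in \eqref{omega} removes exactly the longitudinal expansion.
\end{example}

\begin{example}
For an integer $N\ge3$, give $\mathbb R\times\mathbb R^{N-1}$ Lebesgue measure and the time separation $\sqrt{(t'-t)^2-\|x'-x\|_\infty^2}$, defined when $t'-t\ge\|x'-x\|_\infty$. Let $H$ be minus the cost, viewed as a convex function of the displacement. Approximate $H$ from below, on a compact set, by an increasing sequence of smooth uniformly convex functions. For these costs the Jacobian of displacement interpolation has concave $N$-th root. Passing to the limit gives $\BM_p(0,N)$, as in the argument of Cordero-Erausquin, Sturm and Villani for normed spaces \cite{Vi}. Theorems A and B apply, although a translation by $(2,1,0,\dots,0)$ can be carried out entirely along branching geodesics.
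\end{example}

\end{document}
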